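\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}

\renewcommand{\P}{{\sf P}}
\newcommand{\E}{{\sf E}}
\newcommand{\Q}{{\sf Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\st}[1]{\medskip{\sc #1.}}
\newcommand{\pf}{\smallskip P r o o f.\ }

\title{A two-term Berry--Esseen estimate for logarithms of
$L$-functions with an application to Hejhal's conjecture on the
zeros of linear combinations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small
\centerline{\bf Abstract.}
\smallskip

Let $F$ be a linear combination of at least two orthogonal
$L$-functions which satisfy Selberg's density estimate. For the
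number of zeros of $F$ with $\Re s>\frac12+\alpha$, $T<\Im s\le2T$,
the formula
$$
N_F\big(\tfrac12+\alpha,T\big)\sim
\frac{K_F\,T}{\alpha\sqrt{\log(1/\alpha)}}
$$
is proved, with an explicit constant $K_F$, whenever $\alpha\to0$ and
$\alpha\log T/\log\log\log T\to\infty$. Under the Riemann hypothesis
for the summands it is enough that $\alpha\to0$ and
$\alpha\log T\to\infty$. This proves a conjecture of Hejhal in its
whole range, for any number of summands and any coefficients. The
formula was known for $\alpha\ge(\log T)^{-\vartheta}$ with a small
$\vartheta>0$. In one step of the proof
the error of the normal approximation is damped as in
(Korolev and Shevtsova, 2009). As corollaries, unconditional results
are obtained for the Davenport--Heilbronn function, for Epstein and
Hurwitz zeta functions, and for the $a$-points of the Riemann zeta
function.
}

\section{Introduction}

Let $L_1,\ldots,L_J$ be functions of the Selberg class (Selberg,
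1992). For $\Re s>1$ write $\log L_j(s)=\sum_nc_j(n)n^{-s}$, where $n$
runs over the prime powers. We will assume that
\begin{equation}\label{A1}
c_j(p^k)\ll1/k,
\end{equation}
that for some constants $n_j>0$ and $C_{jk}$
\begin{equation}\label{A2}
\sum_{p\le x}\frac{c_j(p)\overline{c_k(p)}}p
=\delta_{jk}n_j\log\log x+C_{jk}+o(1),\qquad x\to\infty,
\end{equation}
and that for some $c_0>0$ the zeros $\rho=\beta+i\gamma$ of each $L_j$
satisfy
\begin{equation}\label{A3}
\#\{\rho\colon\beta\ge\sigma,\ 0<\gamma\le T\}
\ll T^{1-c_0(\sigma-1/2)}\log T,\qquad\sigma\ge\tfrac12,\ T\ge2.
\end{equation}
Condition \eqref{A3} follows from the Riemann hypothesis for $L_j$. In
the examples of Section 4 all three conditions are theorems.

Put $L_0\equiv1$, $n_0=0$ and consider the function
$$
F(s)=b_0+b_1L_1(s)+\ldots+b_JL_J(s)\not\equiv0
$$
with complex coefficients, $b_1\cdots b_J\ne0$. The set
$\J=\{j\colon b_j\ne0\}$ is supposed to have at least two elements. By
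$N_F(\sigma,T)$ we denote the number of zeros of $F$ with
$\Re s>\sigma$, $T<\Im s\le2T$, counted with multiplicity.

It has been known since (Davenport and Heilbronn, 1936) that $F$ may
satisfy a functional equation and still have many zeros off the
critical line. For such functions Bombieri and Hejhal (1995) showed,
under the Riemann hypothesis for the summands and a hypothesis on the
spacing of their zeros, that the exceptional zeros have density zero.
The next question is how they are distributed as one approaches the
line. For two summands Hejhal (2000) conjectured that
\begin{equation}\label{H}
N_F\big(\tfrac12+\alpha,T\big)\sim
\frac{K_F\,T}{\alpha\sqrt{\log(1/\alpha)}}
\end{equation}
with $K_F=\sqrt{n_1+n_2}/(8\pi^{3/2})$, in a range of the form
\begin{equation}\label{Hrange}
\frac{(\log\log T)^{\varkappa}}{\log T}\le\alpha\le
\frac1{(\log T)^{\eps}},
\end{equation}
where $\varkappa$ and $\eps$ are positive constants. The best result
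known to us is due to Lamzouri and Lee (2024). They proved \eqref{H},
for any number of summands, when
$(\log T)^{-\vartheta}\le\alpha\le1/\log\log T$, where $\vartheta$ is
a small constant of order $1/J$.

Here \eqref{H} will be proved in a range which contains
\eqref{Hrange} for all $\varkappa,\eps>0$, with
\begin{equation}\label{K}
K_F=\frac1{4\sqrt2\,\pi}\;\E\max_{j\in\J}\sqrt{n_j}\,\mathcal N_j,
\end{equation}
where the $\mathcal N_j$ are independent standard normal variables.
For two summands \eqref{K} is Hejhal's constant.

The problem is one of the accuracy of the normal approximation. On the
line $\Re s=\frac12+\alpha$ the functions $\log L_j$ behave like
normal variables with standard deviations of order
$$
B=\sqrt{\log(1/\alpha)}.
$$
The mean value of $\log|F|$ is of order $B$, and to count the zeros
one must know its increments with an error $o(1/B)$.

Our approach has two points in common with the paper (Korolev and Shevtsova, 2009),
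where the Berry--Esseen bound is given the form
$C(\beta^3+1)/\sqrt n$, with $\beta^3$ the third absolute moment.
The first is to keep the Lyapunov fraction
apart from a second term, which contains no third moments and can be
removed by a passage to the limit in a free parameter. In our problem
the Lyapunov fraction is of order $B^{-3}$ and is harmless, whereas
the second term has the critical order $1/B$; see \eqref{two} below.
The second is the combination of lemmas 2 and 3 of that paper, which
rest on (Prawitz, 1973) and (Tyurin, 2009): the error caused by one
summand stays multiplied by a majorant for all the other summands. In
our lemma 3 we follow this for characteristic functions. The actual
summands $p^{-it}$ are not independent, and lemmas 1 and 2 give a form
of the same principle which is valid for them. They attach the factor
$1/B$ to the errors we meet, including the one due to the singularity
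of $\log|F|$.

Some other ingredients also have predecessors. Blocks of primes with
Taylor polynomials of growing degrees were used in (Harper, 2013) and
(Radziwi\l\l\ and Soundararajan, 2015). Polynomial majorants for
indicators appear in (Diakonikolas et al., 2010) and, for the zeta
function, in (Arguin, Bourgade and Radziwi\l\l, 2020). Lemma 4 is a
version of an argument of Selberg (1946).

Section 2 contains the two basic estimates, for smooth functions of
the logarithms (theorem 1) and for the small values of $F$ (theorem
2). In Section 3 we deduce \eqref{H} from them (theorem 3). Section 4
is devoted to unconditional examples.

\section{The basic estimates}

\subsection{Formulations and discussion}

Denote $u=\alpha\log T$. All asymptotic statements refer to an
arbitrary sequence of pairs $(\alpha,T)$ such that $T\to\infty$,
$\alpha\to0$ and one of the following conditions holds:
\begin{itemize}
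\item[(I)] $u/\log\log\log T\to\infty$;
\item[(II)] $u\to\infty$, and $L_1,\ldots,L_J$ satisfy the Riemann
hypothesis.
\end{itemize}
Inequalities are claimed far enough along the sequence. In particular
$B^2\le\log\log T$, so that in case (I) we have $e^{-cu}=o(1/B)$ for
every fixed $c>0$. Implied constants may depend on $F$ and on the
parameters which are declared fixed.

The symbols $\P_T$ and $\E_T$ refer to the uniform distribution of $t$
on $[T,2T]$. For $\Re z>0$ set
$$
Z(z)=\big(\log L_j(\tfrac12+z+it)\big)_{j=1}^J\in\CC^J=\R^{2J}.
$$
The logarithms are continued along horizontal rays, which defines
$Z(z)$ for almost all $t$. For $y\in\CC^J$ put $y_0=0$ and
$$
m(y)=\log\sum_{j\in\J}|b_je^{y_j}|,\qquad
r(y)=e^{-m(y)}\Big|\sum_{j\in\J}b_je^{y_j}\Big|,
$$
$$
g(y)=\sum_{j,k\in\J,\ j<k}\big(1+|\Re(y_j-y_k)|\big)^{-2}.
$$
Thus $0\le r\le1$ and $\log|F|=m(Z)+\log r(Z)$. The function $g$ is
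small unless two summands of $F$ are of comparable size.

Let $G_\alpha$ be the centered normal vector in $\CC^J$ with
$\E G_{\alpha,j}G_{\alpha,k}=0$ and
$\E G_{\alpha,j}\overline{G_{\alpha,k}}
=\sum_nc_j(n)\overline{c_k(n)}n^{-1-2\alpha}$. By \eqref{A1},
\eqref{A2} and partial summation, its real covariance matrix is
\begin{equation}\label{cov}
\Sigma(\alpha)=B^2\Sigma_0+\Sigma_1+o(1),
\end{equation}
where $\Sigma_1$ is constant and $\Sigma_0$ is diagonal, with the
entry $n_j/2$ at both $\Re y_j$ and $\Im y_j$.

\st{Theorem 1} {\it Let $\Psi\colon\CC^J\to\R$ be a fixed smooth
function with bounded gradient, whose second derivatives are $O(g)$.
Then in each of the cases {\rm(I), (II)}}
$$
\E_T\Psi(Z(\alpha))=\E\Psi(G_\alpha)+o(1/B).
$$

\st{Theorem 2} {\it In each of the cases {\rm(I), (II)}}
$$
\E_T\log^2r(Z(\alpha))\ll1/B.
$$

\st{Remark 1} For the functions $\Psi$ which we need, the relative
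error in theorem 1 is $o(B^{-2})$. For comparison, on the critical
line itself the rates in Selberg's central limit theorem obtained in
(Tsang, 1984) and (Roberts, 2022) correspond to $B^{-1+o(1)}$, with
$B^2=\log\log T$.

\st{Remark 2} Two summands of $F$ are comparable with probability
$O(1/B)$. Theorem 2 says that cancellation between the summands costs
no more than this. No averaging over the coefficients $b_j$ is
involved.

\subsection{Proofs of the basic estimates}

\subsubsection{Auxiliary statements}

We begin with some elementary properties of $m$, $r$ and $g$. The
functions $m$ and $r$ are Lipschitz with the constants 1 and 2. If
$b_je^{y_j-m(y)}=\pi_je^{i\phi_j}$ with $\pi_j>0$, then
$$
1-r^2=2\sum_{j<k}\pi_j\pi_k\big(1-\cos(\phi_j-\phi_k)\big),\qquad
\frac{\partial m}{\partial\Re y_j}=\pi_j,\qquad
\frac{\partial\pi_j}{\partial\Re y_k}=\pi_j(\delta_{jk}-\pi_k).
$$
Since $\pi_j\pi_k\ll e^{-|\Re(y_j-y_k)|}$, for every fixed multi-index
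$\nu$, including $\nu=0$, we have
\begin{equation}\label{wall}
|\partial^\nu(1-r^2)|\ll g,\qquad|\nabla^2m|\ll g.
\end{equation}
In particular, $g\gg1$ where $r\le\frac12$.

A positive function $w$ on $\R^d$ will be called {\it moderate} of
order $q\in\mathbb N$ if $w(y+z)\le w(y)(1+|z|)^q$ for all $y,z$.
Products of moderate functions are moderate. The function $g$ is
moderate, because $g(y+z)\le g(y)(1+2|z|)^2$.

In each dimension fix an even probability density $\kappa$ of the
Schwartz class such that $\widehat\kappa(x)=0$ for $|x|\ge\frac12$.
The functions $x^\nu\widehat\kappa(x)$ form a bounded set in the
Schwartz space. Hence for each $q$
\begin{equation}\label{kap}
\sup_\nu\int|\partial^\nu\kappa(z)|(1+|z|)^q\,dz<\infty.
\end{equation}
Put $\kappa_H(z)=H^d\kappa(Hz)$.

Let $\omega_p$ be independent random variables, uniform on the unit
circle. A function of the $\omega_p$ which stands under the sign
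$\E_T$ is evaluated at $\omega_p=p^{-it}$. The {\it length} of a
trigonometric polynomial $U$ is the largest value of
$\prod p^{|k_p|}$ over its monomials $\prod\omega_p^{k_p}$. A
polynomial of length $N$ has at most $N^2$ monomials, its coefficients
do not exceed $\E|U|$, and its non-zero frequencies in $t$ are at
least $1/N$ in modulus. Therefore
\begin{equation}\label{mv}
\E_TU=\E U+O\big(T^{-1/2}\E|U|\big)\qquad\text{if }N\le T^{1/6}.
\end{equation}

Everywhere below
$$
X=T^\delta,\qquad\delta\ge(\log T)^{-1/2},\qquad\lambda=\log X,\qquad
T_*=\exp\sqrt{\log T}.
$$
A {\it prime sum of size} $H$ is a vector
$S=\sum_{p\le X}\xi_p(\omega_p)$, where $|\xi_p|\le Hp^{-1/2}$ and
$\xi_p$ is a linear combination of the $\omega_p^k$ with $k\ne0$,
$p^{|k|}\le p^2T_*$. It is {\it tame} if $H\ll1$ and
$\sum_p\sup|\xi_p|^2\ll1$. By Hoeffding's inequality, the moments of a
tame sum of any fixed order are bounded under $\E$.

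\st{Lemma 1} {\it Fix $d$ and $q$. There is $c>0$ with the following
property. Let $T$ be large, $1\le H\le(\log T)^{1/5}$ and
$\delta\le cH^{-2}$. Let $S$ be a prime sum of size $H$ in $\R^d$ and
let $w$ be moderate of order $q$. Then $\E_Tw(S)\ll\E w(S)$. If a
smooth real function $f$ satisfies $|\partial^\nu f|\le w$ for all
$|\nu|\ge2$, then
$$
|\E_Tf(S)-\E f(S)|\ll\E w(S)+T^{-1/2}\E|f(S)|.
$$
The constants depend only on $d$ and $q$.}

\pf Denote by $\mathcal F$ the class of such functions $f$. It is
closed under differentiation. By \eqref{kap}, a suitable multiple
$\widetilde w$ of $w*\kappa$ satisfies $w\le\widetilde w\le Cw$ and
$\widetilde w/C\in\mathcal F$.

Let $Y_j$ be the part of $S$ over the primes with
$e^{-j}\lambda<\log p\le e^{1-j}\lambda$, where $1\le j\le n$ and
$n\ll\log\log T$. Put $S_j=Y_{j+1}+\ldots+Y_n$, so that $S_0=S$ and
$S_n=0$. In each block $\sum1/p\ll1$, and Hoeffding's inequality gives
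$\E e^{a|Y_j|}\le e^{O(H^2)}$ for fixed $a$. Since
$w(S_{j-1})\ge w(S_j)(1+|Y_j|)^{-q}$, independence and Jensen's
inequality yield
\begin{equation}\label{back}
\E w(S_j)\le e^{O(H^2)}\,\E w(S_{j-1}).
\end{equation}

Let $K$ be a positive integer. We prove by descending induction on $j$
that for every $f\in\mathcal F$ there are real polynomials $U,W$ in
the coordinates of $Y_{j+1},\ldots,Y_n$, of degree at most $2Ki+2q$ in
$Y_i$, such that
\begin{equation}\label{sand}
|f(S_j)-U|\le W\ \text{ everywhere},\qquad\E W\le\eps_j\,\E w(S_j).
\end{equation}
Here $\eps_n=0$ and $\eps_{j-1}=M(\eps_j+4^{-Kj})$, where
$M=e^{O(H^2)}$ does not depend on $K$.

For $j=n$ take $U=f(0)$, $W=0$. Suppose that the statement holds for
some $j\ge1$. Applying it to $\widetilde w/C$ we get a polynomial
\begin{equation}\label{maj}
V\ge w(S_j),\qquad\E V\le C(1+2\eps_j)\,\E w(S_j).
\end{equation}
Let $U_\nu,W_\nu$ correspond to $\partial^\nu f$. Put $k=2Kj$ and
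$$
U=\sum_{|\nu|<k}U_\nu\frac{Y_j^\nu}{\nu!},\qquad
W=\sum_{|\nu|<k}W_\nu\frac{1+|Y_j|^{2\lceil|\nu|/2\rceil}}{\nu!}
+V\,(2+2|Y_j|^2)^q\,\frac{(d|Y_j|^2)^{k/2}}{k!}.
$$
The remainder of order $k$ in Taylor's formula for $f(S_j+Y_j)$ is at
most $w(S_j)(1+|Y_j|)^q(\sqrt d\,|Y_j|)^k/k!$. Hence
$|f(S_{j-1})-U|\le W$. The factors at the $W_\nu$ have the sum
$O(e^{(d+1)|Y_j|})$, and the last fraction is at most
$2^{-k}e^{2\sqrt d|Y_j|}$. As $Y_j$ is independent of $W_\nu$ and $V$,
the second inequality in \eqref{sand} for $j-1$ follows from
\eqref{back} and \eqref{maj}. The induction is complete.

Choose $K\ll H^2$ with $4^K\ge2M$. Then
$\eps_0=\sum_jM^j4^{-Kj}\le1$. For $j=0$ the logarithms of the lengths
of $U$, $W$ and $V$ do not exceed
$$
\sum_{i\le n}(2Ki+2q)(2e^{1-i}\lambda+\log T_*)
\ll H^2\big(\lambda+n^2\sqrt{\log T}\big).
$$
So the lengths are at most $T^{1/6}$ if $c$ is small. It remains to
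apply \eqref{mv} to these three polynomials, using $V,W\ge0$ and
$|U|\le|f(S)|+W$. Q.~E.~D.

\medskip

Fix a smooth function $v\colon\R\to[0,1]$ equal to 1 on
$(-\infty,\frac12]$ and to 0 on $[1,\infty)$. Define the vectors
$P^\circ(z)$ and $R(z)$ by
$$
P_j^\circ(z)=\sum_nc_j(n)\,v\Big(\frac{\log n}\lambda\Big)
n^{-1/2-z-it},\qquad R(z)=Z(z)-P^\circ(z).
$$
Deleting the terms with $n=p^k>p^2T_*$ we obtain a prime sum $P(z)$ of
bounded size. The deleted terms have $k\ge3$ and $n>T_*$. So, for
$\Re z\ge0$, their sum and its derivative in $z$ are $O(T_*^{-1/10})$,
and
\begin{equation}\label{ZPR}
Z(z)=P(z)+R(z)+O(T_*^{-1/10}).
\end{equation}
The sum $P'(z)/\lambda$ is tame, uniformly in $\Re z\ge0$.

\st{Lemma 2} {\it Let $0<a\le\alpha^{1/2}$ and
$\lambda\ge2\alpha^{-1/2}$. Let $S$ be obtained from $P(a)$ by
deleting any set of primes with $\log p>\alpha^{-1/2}$. For a tame sum
$D$ and fixed $q$ we have, uniformly in $X$,}
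$$
\E\,g(S)(1+|D|)^q\ll1/B.
$$

\pf Divide the primes into two classes according to whether
$\log p\le\alpha^{-1/4}$ or not. Let $S=S'+S''$ and $D=D'+D''$ be the
corresponding decompositions. For $\log p\le\alpha^{-1/2}$ we have
$p^{-a}v(\log p/\lambda)\ge1/e$. So by \eqref{A2}, for distinct
$j,k\in\J$, both $\Re(S'_j-S'_k)$ and $\Re(S''_j-S''_k)$ have variance
$\gg B^2$. The sums of the third absolute moments of their terms are
bounded. By the Berry--Esseen inequality, each of these variables
falls into any unit interval with probability $O(B^{-3}+B^{-1})$.
Hence $\E g(y+S')$ and $\E g(y+S'')$ are $O(1/B)$ uniformly in $y$.
Now use $(1+|D|)^q\ll(1+|D'|)^q+(1+|D''|)^q$, and integrate each term
first over the class on which its factor does not depend. Q.~E.~D.

\st{Lemma 3} {\it Fix $\delta$ and $H$. Let $f=\Psi*\kappa_H$, where
$\Psi(y)\ll1+|y|$, and let $G$ be the centered normal vector with the
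same covariance matrix $\Sigma$ as $P(\alpha)$ has under $\E$. Then
$\Sigma=\Sigma(\alpha)+o(1)$ and}
$$
\E f(P(\alpha))-\E f(G)\ll B^{-3/2}.
$$

\pf The first assertion holds because $\alpha\lambda\to\infty$. Let
$\varphi_p(x)$ be the characteristic function of the term $\xi_p$ of
$P(\alpha)$, and let $s_p=\E\langle x,\xi_p\rangle^2$. Taylor's
formula, applied to $\varphi_p$ and to $|\varphi_p|^2$, gives
$$
|\varphi_p(x)-e^{-s_p/2}|\ll|x|^3p^{-3/2},\qquad
|\varphi_p(x)|\le\exp\{-s_p/2+C|x|^3p^{-3/2}\}.
$$
Replace the factors $\varphi_p$ by $e^{-s_p/2}$ one at a time, keeping
the majorants of all the other factors. For $|x|\le H$ we obtain
$$
\Big|\prod_p\varphi_p(x)-e^{-\langle\Sigma x,x\rangle/2}\Big|
\ll|x|^3e^{-\langle\Sigma x,x\rangle/2}.
$$
By \eqref{cov} and Fourier inversion, the laws of $P(\alpha)$ and $G$,
convolved with $\kappa_H$, have densities which differ by
$O(B^{-2J-3})$. So the ball $|y|\le B^{1+1/(4J+2)}$ contributes
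$O(B^{-3/2})$ to the difference of the integrals of $\Psi$. The same
is true of its complement, since both laws have $q$-th moments
$O(B^q)$ for every fixed $q$. Q.~E.~D.

\st{Lemma 4} {\it Fix $q\in\mathbb N$, and let $\delta$ not exceed a
small constant depending on $q$ and $F$. Uniformly in $\delta$, in
$a>0$ and in bounded real $h$,
\begin{equation}\label{Ra}
\E_T|R(a+ih)|^q\ll\delta^{-2q}X^{-qa/2}.
\end{equation}
Under the Riemann hypothesis for all $L_j$ there is a tame sum $D_h$,
not depending on $a$, such that for $a\ge1/\lambda$ and $T\le t\le2T$}
\begin{equation}\label{Rb}
|R(a+ih)|\ll X^{-a/2}(\delta^{-1}+|D_h|).
\end{equation}

\pf We consider one function $L=L_j$ and take $h=0$, since a bounded
shift of $t$ changes nothing. Put
$\widetilde v(z)=-\int v'(y)e^{zy}dy$. Then $\widetilde v(0)=1$ and
$\widetilde v(z)\ll e^{\max(\Re z,\Re z/2)}(1+|z|)^{-2}$. Let
$s=\frac12+a+it$. Moving the contour to the left in the integral of
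$\frac{L'}L(s+z)\widetilde v(\lambda z)/z$ over $\Re z=2$, we get
\begin{equation}\label{expl}
\frac{L'}L(s)=(P_j^\circ)'(a)+
\sum_\rho\frac{\widetilde v(\lambda(\rho-s))}{s-\rho}+O(X^{-a/2}/T).
\end{equation}
The sum is over the non-trivial zeros, and the error term accounts for
the trivial zeros and the pole. For each zero denote
$x=\lambda|\beta-\frac12|$ and $\tau=\lambda|t-\gamma|$, and put
$E(t)=\sum_\rho(1+\tau^2)^{-1}$. Integration of \eqref{expl} from $a$
to $\infty$ gives
\begin{equation}\label{Rpt}
|R_j(a)|\ll X^{-a/2}
\Big(1+\sum_\rho\frac{e^x\log(2+1/\tau)}{1+\tau^2}\Big).
\end{equation}
Under the Riemann hypothesis, for $a\ge1/\lambda$ we have
$|s-\rho|\ge1/\lambda$, and the sum in \eqref{Rpt} may be replaced by
$E(t)$.

Let $k$ be fixed and $k\delta\le\min(c_0/2,1)$. By \eqref{A3} and the
symmetry of the zeros,
$\sum_{T/2\le\gamma\le3T}e^{kx}\ll T\log T$. The other zeros
contribute $O(1)$ to the following sum for each $t$, and therefore
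\begin{equation}\label{zd}
\E_T\sum_\rho\frac{e^{kx}\log^k(2+1/\tau)}{1+\tau^2}\ll\delta^{-1}.
\end{equation}

Now we estimate $E(t)$. Let $l_0$ be a large fixed integer, and let
$l=l(t)$ be the least integer $l\ge l_0$ such that
$4x\le l+\log(1+\tau)$ for all zeros. Then $l\le3\lambda$ and
$x^2\le(l^2+\tau^2)/8$. Take $a=l/\lambda$. The zeros $\rho$ and
$1-\overline\rho$ contribute to
$\lambda^{-1}\sum_\rho\Re\frac1{s-\rho}$ the quantity
$$
\frac{2l(l^2+\tau^2-x^2)}{((l-x)^2+\tau^2)((l+x)^2+\tau^2)}
\gg\frac l{l^2+\tau^2}
$$
(a zero on the critical line contributes half of it). Their terms in
\eqref{expl}, divided by $\lambda$, are
$\ll e^{x-l/2}(l^2+\tau^2)^{-3/2}\ll e^{-l/4}(l^2+\tau^2)^{-1}$, which
is much smaller if $l_0$ is large. Comparing \eqref{expl} with
Hadamard's formula
$\Re\frac{L'}L(s)=\sum_\rho\Re\frac1{s-\rho}+O(\log T)$, we find
\begin{equation}\label{Et}
E(t)\le l\sum_\rho\frac l{l^2+\tau^2}
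\ll l\big(\delta^{-1}+|P'(l/\lambda)|/\lambda\big).
\end{equation}
Under the Riemann hypothesis $l(t)=l_0$, and \eqref{Rb} follows with
$D_0=P'(l_0/\lambda)/\lambda$.

In general, if $l(t)>l\ge l_0$, then $e^{8x}>e^{2l}(1+\tau^2)$ for
some zero. By \eqref{zd}, $\P_T(l(t)>l)\ll\delta^{-1}e^{-2l}$. By
lemma 1, the tame sums $P'(l/\lambda)/\lambda$ have bounded moments of
order $4q$ under $\E_T$, uniformly in $l$. Summing over the values of
$l(t)$ and using \eqref{Et} and the Cauchy--Schwarz inequality, we get
$\E_TE(t)^{2q-1}\ll\delta^{-2q}$. Finally, by H\"older's inequality,
the $q$-th power of the sum in \eqref{Rpt} is at most $E(t)^{2q-1}$
plus the sum in \eqref{zd} with $k=2q$. This proves \eqref{Ra}.
Q.~E.~D.

\st{Remark 3} Apart from the polynomial growth of $F$ in vertical
strips, the functional equation is used only in lemma 4. The removal
of finitely many Euler factors from $L_j$ changes $R(z)$ by an
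analytic function which is $O(X^{-\Re z/2})$. So all the results
remain valid after such a removal.

\st{Lemma 5} {\it Fix $q\in\mathbb N$. Uniformly in bounded $z$ with
$\Re z\ge\alpha/4$ we have $\E_T|Z(z)|^q\ll B^q$ and}
$$
\E_T\,g(Z(\alpha))\big(1+|Z(z)-Z(\alpha)|\big)^q
\ll\frac{(|z|/\alpha)^q}B.
$$

\pf Fix a small $\delta$. The first estimate follows from \eqref{ZPR},
\eqref{Ra}, lemma 1 and Hoeffding's inequality, since
$\sum_pp^{-1-\alpha/2}\ll B^2$. Further,
$|n^{-z}-n^{-\alpha}|\le5|z|n^{-\alpha/4}\log n$, so that
$D=\alpha(P(z)-P(\alpha))/|z|$ is tame. The quantity under the sign
$\E_T$ in the second estimate is
$$
\ll(|z|/\alpha)^q\,g(P(\alpha))
\big(1+|D|+|R(\alpha)|+|R(z)|\big)^{q+2}.
$$
In case (I), by \eqref{Ra}, the terms $|R|^{q+2}$ have the means
$O(e^{-\delta u/8})=o(1/B)$. In case (II), by \eqref{Rb}, the
remainders may be replaced by tame sums. What is left is estimated by
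lemmas 1 and 2. Q.~E.~D.

\medskip

The next lemma shows that the summands of $F$ are very unlikely to
cancel at several distances from the critical line simultaneously.

\st{Lemma 6} {\it Fix $k\in\mathbb N$. Let $2^k\le H\le\alpha^{-1/8}$
and $a_i=H^{3+i/k}\alpha$, $i=1,\ldots,k$. Then, uniformly in $H$,}
$$
\P_T\Big(\max_{i\le k}r(Z(a_i))\le1/H\Big)\ll H^{-k/2}B^{-1}.
$$

\pf Take $\delta=cH^{-2}$ with a small fixed $c$. Then
$a_i\le\alpha^{1/2}$ and $a_i\lambda\ge cHu\to\infty$. Denote
$P^i=P(a_i)$, $q=2k+2$ and $\chi(y)=(1+H^2r(y)^2)^{-1}$. We have
$\chi\le1$ and $\chi(y+z)\le\chi(y)(1+2H|z|)^2$. On the event under
consideration $g(Z(a_1))\gg1$ and $\chi(Z(a_i))\ge\frac12$. By
\eqref{ZPR}, its indicator is
$$
\ll g(P^1)\prod_i\chi(P^i)\cdot\Big(1+H\sum_i|R(a_i)|\Big)^q.
$$
In case (I), \eqref{Ra} gives
$\E_T(H|R(a_i)|)^q\ll H^{5q}e^{-cHu}\ll H^{-k}/B$, and we put $D=0$.
In case (II), \eqref{Rb} gives $H|R(a_i)|\ll1+|D|$ with a tame sum
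$D$. So in both cases it suffices to estimate the mean of
\begin{equation}\label{prod}
g(P^1)(1+|D|)^q\prod_i\chi(P^i).
\end{equation}
This is a moderate function, of fixed order, of the prime sum
$(HP^1,\ldots,HP^k,D)$ of size $O(H)$. Since $H\le(\log T)^{1/8}$,
lemma 1 allows us to replace $\E_T$ by $\E$.

The sets $\mathcal B_l=\{p\colon1<a_l\log p\le2\}$, $l\le k$, are
disjoint. Let $Y^{il}$ be the part of $P^i$ over $\mathcal B_l$. We
first show that
\begin{equation}\label{one}
\sup_y\E\chi(y+Y^{ii})\ll1/H.
\end{equation}
The third derivatives of $\chi$ are $O(H^6)$ by \eqref{wall}. The sum
of the third absolute moments of the terms of $Y^{ii}$ is
$\ll e^{-1/(2a_i)}\le e^{-H^4/2}$. So Lindeberg's replacement argument
reduces \eqref{one} to the case of a normal vector with the same
covariance matrix. By \eqref{A2}, this matrix tends, uniformly in $H$,
to the non-singular matrix $\Sigma_0\int_1^2e^{-2x}dx/x$.

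If $r(y)\le\eps\le1/(8J)$, then $|b_je^{y_j}|\ge e^{m(y)}/(4J)$ for
some $j\ge1$, and hence
$$
\Big|1+(b_je^{y_j})^{-1}\sum_{l\ne j}b_le^{y_l}\Big|\le4J\eps.
$$
Given the other coordinates, this confines $\Re y_j$ to an interval of
length $O(\eps)$. Thus, for our normal law and any of its translates,
the set $\{r\le\eps\}$ has probability $O(\eps)$. This implies
\eqref{one}.

Now condition on the primes outside $\bigcup\mathcal B_l$. Let $S$ and
$D^*$ be the parts of $P^1$ and $D$ over these primes. The sums
$Y^{1l}$ and $D-D^*$ are tame. For $l<i$ the sum $HY^{il}$ is tame as
well, because $p^{-a_i}\le\exp(-H^{1/k})$ on $\mathcal B_l$. Put
$\widetilde P^i=P^i-\sum_{l<i}Y^{il}$. Then \eqref{prod} does not
exceed
$$
g(S)(1+|D^*|)^q\cdot V\prod_i\chi(\widetilde P^i),
$$
where $V$ depends only on the primes of $\bigcup\mathcal B_l$ and
$\E V^2\ll1$. The vector $\widetilde P^i$ does not depend on
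$\mathcal B_1,\ldots,\mathcal B_{i-1}$. Integrating over
$\mathcal B_1,\mathcal B_2,\ldots$ in this order and using
\eqref{one}, we see that the conditional mean of
$\prod_i\chi(\widetilde P^i)$ is $O(H^{-k})$. By the Cauchy--Schwarz
inequality and $\chi\le1$, that of $V\prod_i\chi(\widetilde P^i)$ is
$O(H^{-k/2})$. Finally, $\E g(S)(1+|D^*|)^q\ll1/B$ by lemma 2.
Q.~E.~D.

\medskip

For a segment $I$ let $\|\cdot\|_I$ be the $L^4$-norm with respect to
the normalized length on $I$.

\st{Lemma 7} {\it Let $f$ be analytic, with $|f|\le1$, in the closed
unit disc. Let a point $a$ and a segment $I$ of length at least $\eps$
lie in the disc $|z|\le1-\eps$. Then}
$$
\big\|\log|f|\big\|_I\ll\eps^{-3}\log\frac1{|f(a)|}.
$$

\pf We may assume that $f(a)\ne0$. By the Poisson--Jensen formula,
$-\log|f|$ is a positive combination of Poisson kernels and of Green
functions
$$
\Gamma(z,\rho)=\frac12\log
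\Big(1+\frac{(1-|z|^2)(1-|\rho|^2)}{|z-\rho|^2}\Big).
$$
By Minkowski's inequality it suffices to consider each of them. For
$|z|\le1-\eps$ a Poisson kernel lies between $\eps/2$ and $2/\eps$.
Next, $\Gamma(a,\rho)\gg\eps(1-|\rho|)$. If $1-|\rho|\le\eps/2$, then
$\Gamma(z,\rho)\le4\eps^{-2}(1-|\rho|)$ on $I$. Otherwise we use
$\Gamma(z,\rho)\le\log(2/|z-\rho|)$ and get
$\|\Gamma(\cdot,\rho)\|_I\ll\log(2/\eps)\ll\eps^{-2}(1-|\rho|)$.
Q.~E.~D.

\subsubsection{Proof of theorem 1}

Fix $H\ge1$ and then a sufficiently small $\delta>0$. Write
$P=P(\alpha)$, $R=R(\alpha)$. We first show that
\begin{equation}\label{ZP}
\E_T\Psi(Z(\alpha))-\E_T\Psi(P)=o(1/B).
\end{equation}
By \eqref{ZPR} we may replace $Z(\alpha)$ by $P+R$. In case (I) it is
then enough to note that $\E_T|R|\ll e^{-\delta u/2}$. In case (II) we
write
$$
\Psi(P+R)-\Psi(P)=\langle\nabla\Psi(P),R\rangle
+O\big(g(P)(1+|R|)^2|R|^2\big).
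$$
By \eqref{Rb} and lemmas 1 and 2, the mean of the error term is
$O(e^{-\delta u}/B)$. The function $R$ is now analytic in
$\frac12+z+it$, so that $R=dR_1/dt$, where
$$
R_1=i\int_\alpha^\infty R(a)\,da,\qquad
|R_1|\ll\lambda^{-1}e^{-\delta u/2}(1+|D_0|).
$$
Integrating by parts in $t$ and using lemmas 1 and 2 once more, we
obtain
$$
\E_T\langle\nabla\Psi(P),R\rangle\ll\frac XT+e^{-\delta u/2}\,
\E_T\,g(P)\frac{|P'(\alpha)|}\lambda(1+|D_0|)
\ll\frac XT+\frac{e^{-\delta u/2}}B.
$$
Since $u\to\infty$, this proves \eqref{ZP}.

Let $f=\Psi*\kappa_H$. In the rest of the proof the constants $C$ do
not depend on $H$ and $\delta$. Since $\kappa$ is even and $g$ is
moderate, Taylor's formula and \eqref{kap} give
$$
|f-\Psi|\le CH^{-2}g,\qquad
|\partial^\nu f|\le CH^{|\nu|-2}g\quad(|\nu|\ge2).
$$
By lemmas 1 and 2 and by \eqref{cov}, each of $\E_Tg(P)$, $\E g(P)$
and $\E g(G)$ is at most $C/B$, where $G$ is the vector of lemma 3.
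Apply lemma 1 to the sum $HP$, the function $f(y/H)$ and
$w(y)=CH^{-2}g(y/H)$. Together with lemma 3 this yields the two-term
estimate
\begin{equation}\label{two}
|\E_T\Psi(P)-\E\Psi(G)|\le\frac{C(H)}{B^{3/2}}+\frac C{H^2B}.
\end{equation}

The covariance matrices of $G$ and $G_\alpha$ differ by $o(1)$. Along
the segment joining them, the derivative of the normal expectation of
$\Psi$ is a combination of expectations of second derivatives of
$\Psi$, with coefficients $o(1)$. Each of these expectations is
$O(1/B)$. Hence $\E\Psi(G)-\E\Psi(G_\alpha)=o(1/B)$, and
$$
\limsup B\,|\E_T\Psi(Z(\alpha))-\E\Psi(G_\alpha)|\le CH^{-2}.
$$
The left-hand side does not depend on $H$, and we let $H\to\infty$.
Q.~E.~D.

\subsubsection{Proof of theorem 2}

Let $I=\{\alpha+ih\colon|h|\le\alpha/4\}$ and
$\Theta=\|\log r(Z(\cdot))\|_I$. Introduce the measure
$$
d\Q=B\,g(Z(\alpha))\,d\P_T.
$$
By lemma 5 its mass is bounded. From \eqref{wall} we have
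$\log^2r\ll g\cdot(1+\log^2r)$. Therefore, for $z\in I$,
$$
\log^2r(Z(z))\ll g(Z(\alpha))
\big\{(1+|Z(z)-Z(\alpha)|)^4+\log^4r(Z(z))\big\}.
$$
The average of the left-hand side over $z$ and $t$ is at least
$\frac12\E_T\log^2r(Z(\alpha))$. So, by lemma 5, it suffices to prove
that
\begin{equation}\label{goal}
\int\Theta^4\,d\Q\ll1.
\end{equation}

Let $A\ge2\alpha$ be bounded, $\alpha\le a\le A$ and $y\in\CC^J$.
Denote
$$
\Omega=\frac1{\alpha^2}\iint_{|z-A|\le A-\alpha/4}|Z(z)-y|\,d^2z
+|Z(a)-y|+\|Z(\cdot)-y\|_I.
$$
The function $\log|F(\frac12+z+it)|$ is subharmonic in $z$ and does
not exceed $m(y)+|Z(z)-y|$. Taking its means over discs of radius
$\alpha/4$, we see that it is at most $M=m(y)+6\Omega$ in the disc
$|z-A|\le A-\alpha/2$. Apply lemma 7 to $e^{-M}F$ in this disc, with
$\eps\asymp\alpha/A$. At the point $a$ we have
$M-\log|F|\le7\Omega+|\log r(Z(a))|$, and on $I$ we have
$|\log r(Z)|\le M-\log|F|+|Z-y|$. Thus
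\begin{equation}\label{prop}
\Theta\ll(A/\alpha)^3\big(\Omega+|\log r(Z(a))|\big).
\end{equation}

We use \eqref{prop} twice. First take $y=0$, and let $a=A$ be so large
a constant that the first non-zero term of the Dirichlet series of $F$
dominates on the line $\Re s=\frac12+A$. Then $r(Z(A))\gg1$. By lemma
5 and Minkowski's inequality, $\E_T\Omega^8\ll(B/\alpha^2)^8$, so that
\begin{equation}\label{crude}
\int\Theta^8\,d\Q\ll B^9\alpha^{-40}\ll\alpha^{-42}.
\end{equation}

Next let $k=800$, let $H$ and $a_i$ be as in lemma 6, and take
$y=Z(\alpha)$, $A=H^4\alpha$, $a=a_i$. Denote the corresponding
$\Omega$ by $\Omega_i$. By lemma 5 and Minkowski's inequality, the
norm of $\Omega_i$ in $L^{400}(\Q)$ is $O(H^{12})$. Hence
$\Q(\max_i\Omega_i>H^{13})\ll H^{-400}$. By lemma 6, also
$\Q(\max_ir(Z(a_i))\le1/H)\ll H^{-400}$. Outside these two events,
\eqref{prop} with a suitable $i$ gives $\Theta\le CH^{25}$.
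Consequently,
$$
\Q(\Theta>V)\ll V^{-16},\qquad1\le V\le V_0=C\alpha^{-25/8}.
$$
So the set $\{\Theta\le V_0\}$ makes a bounded contribution to
\eqref{goal}. By \eqref{crude} and the Cauchy--Schwarz inequality, its
complement contributes $O(\alpha^{-21}\alpha^{25})$. The theorem is
proved.

\section{Hejhal's conjecture}

\subsection{The history of the problem}

The usual way to count the zeros of $F$ is to study the mean value
$$
\mathcal I(\alpha)=\E_T\log|F(\tfrac12+\alpha+it)|.
$$
For fixed $\alpha$ and $F=\zeta-a$ its limit was found by Borchsenius
and Jessen (1948), and an error term was obtained in (Lamzouri, Lester
and Radziwi\l\l, 2019). Near the critical line such mean values were
studied by Selberg (1992) and Tsang (1984). For two summands Hejhal
(2000) obtained upper and lower bounds of the order predicted by
\eqref{H} in the range \eqref{Hrange}, for most values of the
coefficients. The case of more summands is discussed in (Hejhal,
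2004).

Asymptotic formulas for individual functions were obtained later. Ha
and Lee (2018) proved \eqref{H} for $\zeta-a$ and
$\alpha=(\log T)^{-\vartheta}$, $0<\vartheta<1/13$. Lamzouri and Lee
(2024) treated general combinations, under hypotheses somewhat weaker
than \eqref{A1} and \eqref{A3}. In these works the small values of $F$
are controlled by bounds for the moments of $\log|F|$ which lose
powers of $1/\alpha$, and this restricts the range. Theorem 2 has no
such loss.

\subsection{Auxiliary results}

\st{Lemma 8} {\it Let $\Psi(y)=\max_{j\in\J}\Re y_j+O(1)$ be a fixed
continuous function. For fixed $\theta>0$}
$$
\E\Psi(G_\alpha)-\E\Psi(G_{\theta\alpha})
=\frac{2\pi K_F\log\theta+o(1)}B.
$$

\pf Let $\phi_\Sigma$ be the centered normal density with covariance
matrix $\Sigma$. The left-hand side equals
$$
B\int\frac{\Psi(By)}B\,\big(\phi_{\Sigma(\alpha)/B^2}(y)
-\phi_{\Sigma(\theta\alpha)/B^2}(y)\big)\,dy.
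$$
By \eqref{cov}, both matrices here tend to $\Sigma_0$, and their
difference is $B^{-2}(\Sigma_0\log\theta+o(1))$. Near $\Sigma_0$ the
map $\Sigma\mapsto\phi_\Sigma$ is continuously differentiable with
values in $L^1((1+|y|)dy)$. Also $\Psi(By)/B\to\max_{j\in\J}\Re y_j$
uniformly. So the expression equals $B^{-1}(\mu'(1)\log\theta+o(1))$,
where, by \eqref{K},
$$
\mu(x)=\int\max_{j\in\J}\Re y_j\;\phi_{x\Sigma_0}(y)\,dy
=4\pi K_F\sqrt x.
$$
The lemma is proved.

\st{Lemma 9} {\it In each of the cases {\rm(I), (II)}, for fixed
$\theta>0$}
$$
\mathcal I(\alpha)-\mathcal I(\theta\alpha)
=\frac{2\pi K_F\log\theta+o(1)}B.
$$

\pf For $0<\eta<\frac12$ put
$\Psi_\eta=m+\frac12\log(\eta+(1-\eta)r^2)$. By \eqref{wall}, this
function satisfies the conditions of theorem 1 and of lemma 8. The
difference
$$
\Psi_\eta-(m+\log r)=\tfrac12\log\big(1+\eta(1-r^2)/r^2\big)
$$
is non-negative. It is $O(\sqrt\eta\,g)$ if $r\ge\eta^{1/4}$.
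Otherwise it is at most $|\log r|\le4\log^2r/\log(1/\eta)$. By lemma 5
and theorem 2,
$$
0\le\E_T\Psi_\eta(Z(\alpha))-\mathcal I(\alpha)
\le\frac C{B\log(1/\eta)},
$$
where $C$ does not depend on $\eta$. The sequence $(\theta\alpha,T)$
satisfies the same condition, (I) or (II), as $(\alpha,T)$, so this
also holds with $\theta\alpha$ in place of $\alpha$. Apply theorem 1
at both points, then lemma 8, and finally let $\eta\to0$. Q.~E.~D.

\subsection{Main result}

{\sc Theorem 3.} {\it Let conditions \eqref{A1}--\eqref{A3} hold. If
$T\to\infty$, $\alpha\to0$ and
$\alpha\log T/\log\log\log T\to\infty$, then
$$
N_F\big(\tfrac12+\alpha,T\big)
=\frac{(K_F+o(1))\,T}{\alpha\sqrt{\log(1/\alpha)}},
$$
where $K_F>0$ is given by \eqref{K}. If $L_1,\ldots,L_J$ satisfy the
Riemann hypothesis, the same is true whenever $\alpha\to0$ and
$\alpha\log T\to\infty$.}

\pf Let $bn^{-s}$ be the first non-zero term of the Dirichlet series
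of $F$. Apply Littlewood's lemma (Titchmarsh, 1986, \S9.9) to
$n^sF(s)/b$. Since $F$ has polynomial growth, the argument on the
horizontal sides is $O(\log T)$ (ibid., \S9.4). Hence, for fixed
$\theta>0$, lemma 9 gives
$$
\int_\alpha^{\theta\alpha}N_F\big(\tfrac12+a,T\big)\,da
=\frac T{2\pi}\big(\mathcal I(\alpha)-\mathcal I(\theta\alpha)\big)
+O(\alpha T+\log T)=\big(K_F\log\theta+o(1)\big)\frac TB.
$$
The integrand does not increase in $a$. Therefore the lower limit of
$\alpha BN_F(\frac12+\alpha,T)/T$ is at least
$K_F\log\theta/(\theta-1)$ for every $\theta>1$, and its upper limit
is at most $K_F\log\theta/(\theta-1)$ for every $\theta<1$. Letting
$\theta\to1$ completes the proof. Q.~E.~D.

\medskip

The sequence $(\alpha,T)$ in theorem 3 is arbitrary. So, for a
sufficiently large constant $C$ and all large $T$, the number of zeros
is at least half of the main term when $u=C\log\log\log T$, and under
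the Riemann hypothesis when $u=C$. This gives the following bound.

\st{Corollary 1} {\it Under conditions \eqref{A1}--\eqref{A3}, for
large $T$
$$
N_F\big(\tfrac12,T\big)\gg
\frac{T\log T}{\sqrt{\log\log T}\;\log\log\log T}.
$$
Under the Riemann hypothesis for the summands the factor
$\log\log\log T$ may be omitted.}

\st{Remark 4} If $u$ is a small multiple of $\log\log\log T$, then
\eqref{A3} allows the functions $L_j$ themselves to have more zeros to
the right of $\frac12+\alpha$ than \eqref{H} predicts for $F$. This
accounts for the difference between the two ranges in theorem 3. We do
not obtain an asymptotic formula for bounded $u$, nor an upper bound
for $N_F(\frac12,T)$ matching corollary 1.

\section{Unconditional results for some classical functions}

\subsection{Preliminaries}

Estimate \eqref{A3} is known for the Riemann zeta function (Selberg,
1946), for Dirichlet $L$-functions (Fujii, 1974), and for the
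$L$-function of any unitary cuspidal automorphic representation of
${\rm GL}_2$ over $\mathbb Q$ (Beckwith et al., 2023). For the
functions considered below, \eqref{A1} is evident, and \eqref{A2} is
the Mertens theorem for arithmetic progressions or for ideal classes.
Throughout this section $\alpha\to0$ and
$\alpha\log T/\log\log\log T\to\infty$. The first bound of corollary 1
holds for all these examples as well.

\subsection{The case of degree one}

Take $F=\zeta-a$, so that $\J=\{0,1\}$, $n_0=0$ and $n_1=1$.

\st{Corollary 2} {\it For every complex $a\ne0$, the number of
solutions of $\zeta(s)=a$ with $\Re s>\frac12+\alpha$, $T<\Im s\le2T$
is asymptotic to}
$$
\frac T{8\pi^{3/2}\,\alpha\sqrt{\log(1/\alpha)}}.
$$

In particular, the formula of Ha and Lee holds for all
$0<\vartheta<1$.

The Davenport--Heilbronn function is a combination of the
$L$-functions of the two non-real characters modulo 5. For coprime $l$
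and $k$ with $1\le l<k$ and $k\ge3$, the function
$k^{-s}\zeta(s,l/k)$ is a combination of all the $\varphi(k)$
Dirichlet $L$-functions modulo $k$, with non-zero coefficients.
Imprimitive characters are covered by remark 3.

\st{Corollary 3} {\it Formula \eqref{H} holds for the
Davenport--Heilbronn function with $K_F=\sqrt2/(8\pi^{3/2})$, and for
the Hurwitz zeta function $\zeta(s,l/k)$ with}
$$
K_F=\frac1{4\sqrt2\,\pi}\,
\E\max(\mathcal N_1,\ldots,\mathcal N_{\varphi(k)}).
$$

\subsection{The case of Epstein zeta functions}

Consider a positive definite integral binary quadratic form whose
discriminant is fundamental and has class number greater than one. Let
$\mathcal A$ be the corresponding ideal class. Up to a constant
factor, the Epstein zeta function of the form equals
$\sum_\psi\overline{\psi(\mathcal A)}L(s,\psi)$, where $\psi$ runs
over the characters of the class group. Since
$L(s,\psi)=L(s,\overline\psi)$, the distinct summands which occur
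correspond to the pairs $\{\psi,\overline\psi\}$ with
$\Re\psi(\mathcal A)\ne0$.

There are at least two such pairs. Indeed, a group of even order has a
non-trivial real character, and a root of unity of odd order has
non-zero real part. For real $\psi$ the function $L(s,\psi)$ is a
product of two Dirichlet $L$-functions, and $n_\psi=2$. Otherwise it
is the $L$-function of a cusp form of weight one, and $n_\psi=1$.

\st{Corollary 4} {\it For each of these Epstein zeta functions,
formula \eqref{H} holds with
$$
K_F=\frac1{4\sqrt2\,\pi}\,\E\max_\psi\sqrt{n_\psi}\,\mathcal N_\psi,
$$
where the maximum is taken over one character from each pair
$\{\psi,\overline\psi\}$ with $\Re\psi(\mathcal A)\ne0$.}

\vspace{0.5cm}
\small
\centerline{R E F E R E N C E S}

\begin{enumerate}

\item L.-P. Arguin, P. Bourgade and M. Radziwi\l\l. The
Fyodorov--Hiary--Keating conjecture. I. -- arXiv:2007.00988, 2020.

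\item O. Beckwith, D. Liu, J. Thorner and A. Zaharescu. A zero density
estimate and fractional imaginary parts of zeros for ${\rm GL}_2$
$L$-functions. -- {\it Math. Proc. Cambridge Philos. Soc.}, 2023,
Vol.~174.

\item E. Bombieri and D. A. Hejhal. On the distribution of zeros of
linear combinations of Euler products. -- {\it Duke Math. J.}, 1995,
Vol.~80, p.~821--862.

\item V. Borchsenius and B. Jessen. Mean motions and values of the
Riemann zeta function. -- {\it Acta Math.}, 1948, Vol.~80,
p.~97--166.

\item H. Davenport and H. Heilbronn. On the zeros of certain Dirichlet
series. -- {\it J. London Math. Soc.}, 1936, Vol.~11, p.~181--185,
307--312.

\item I. Diakonikolas, P. Gopalan, R. Jaiswal, R. Servedio and
E. Viola. Bounded independence fools halfspaces. -- {\it SIAM J.
Comput.}, 2010, Vol.~39, p.~3441--3462.

\item A. Fujii. On the zeros of Dirichlet $L$-functions. I. -- {\it
Trans. Amer. Math. Soc.}, 1974, Vol.~196, p.~225--235.

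\item J. Ha and Y. Lee. The $a$-values of the Riemann zeta function
near the critical line. -- {\it J. Math. Anal. Appl.}, 2018, Vol.~464.

\item A. J. Harper. Sharp conditional bounds for moments of the
Riemann zeta function. -- arXiv:1305.4618, 2013.

\item D. A. Hejhal. On a result of Selberg concerning zeros of linear
combinations of $L$-functions. -- {\it Internat. Math. Res. Notices},
2000, No.~11, p.~551--577.

\item D. A. Hejhal. On the horizontal distribution of zeros of linear
combinations of Euler products. -- {\it C. R. Math. Acad. Sci. Paris},
2004, Vol.~338.

\item V. Korolev and I. Shevtsova. An improvement of the Berry--Esseen
inequality with applications to Poisson and mixed Poisson random sums.
-- arXiv preprint, December 2009; {\it Scand. Actuarial J.}, 2012,
No.~2, p.~81--105.

\item Y. Lamzouri and Y. Lee. The number of zeros of linear
combinations of $L$-functions near the critical line. -- {\it J. Anal.
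Math.}, 2024, Vol.~152.

\item Y. Lamzouri, S. Lester and M. Radziwi\l\l. Discrepancy bounds
for the distribution of the Riemann zeta-function and applications. --
{\it J. Anal. Math.}, 2019, Vol.~139.

\item H. Prawitz. Ungleichungen f\"ur den absoluten Betrag einer
charakteristischen Funktion. -- {\it Skand. Aktuarietidskr.}, 1973,
No.~1, p.~11--16.

\item M. Radziwi\l\l\ and K. Soundararajan. Moments and distribution
of central $L$-values of quadratic twists of elliptic curves. -- {\it
Invent. Math.}, 2015, Vol.~202, p.~1029--1068.

\item A. Roberts. The multivariate rate of convergence for Selberg's
central limit theorem. -- arXiv:2212.01411, 2022.

\item A. Selberg. Contributions to the theory of the Riemann
zeta-function. -- {\it Arch. Math. Naturvid.}, 1946, Vol.~48, No.~5,
p.~89--155.

\item A. Selberg. Old and new conjectures and results about a class of
Dirichlet series. -- In: {\it Proceedings of the Amalfi Conference on
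Analytic Number Theory}. Univ. Salerno, 1992, p.~367--385.

\item E. C. Titchmarsh. {\it The Theory of the Riemann Zeta-Function}.
2nd ed. Clarendon Press, Oxford, 1986.

\item K.-M. Tsang. {\it The Distribution of the Values of the Riemann
Zeta-Function}. Ph.D. Thesis, Princeton University, 1984.

\item I. Tyurin. New estimates of the convergence rate in the Lyapunov
theorem. -- arXiv:0912.0726, 2009.

\end{enumerate}

\end{document}
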